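\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\dH}{d_{\mathrm{H}}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\PM}{\textup{\textsc{ProbeMatching}}}

\title{Deterministic $(1-\epsilon)$-Approximate Maximum Matching\\ with Polylogarithmic Sensitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A deterministic matching algorithm $A$ has \emph{sensitivity} at most $L$ if $|A(G)\triangle A(G-e)|\le L$ for every graph $G$ and every edge $e$.
Yoshida and Zhou (ITCS 2021) proved that a deterministic constant-factor approximation needs sensitivity $\Omega(\log^* n)$, and left the true bound open.
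For general graphs, no sublinear deterministic bound was known.

We give a deterministic $(1-\epsilon)$-approximation with sensitivity $\poly(\epsilon^{-1}\log n)$ on all graphs.
Even with randomness, the best previous bound for this ratio was $\sqrt n\,(\epsilon^{-1}\log n)^{O(1/\epsilon)}$, due to Yoshida and Zhang.
For arbitrary positive weights, we obtain a deterministic $(1-\epsilon)$-approximation with normalized weighted sensitivity $\poly(\epsilon^{-1}\log n)$, which answers a second question of Yoshida and Zhou.

The main tool is a general derandomization theorem: a good random seed can be chosen for every input in such a way that neighboring inputs receive almost the same seed.
Its proof is probabilistic, and our deterministic algorithms are not efficient.
We apply it to a new polynomial-time randomized algorithm whose sensitivity is polylogarithmic for \emph{every} value of its random bits.
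\end{abstract}

\section{Introduction}
Matchings are used to assign clients to servers, workers to jobs, and donors to patients.
The graphs in these applications contain errors and change over time, and each reassignment has a price.
It is therefore desirable that nearly equal graphs receive nearly equal matchings.
An exact algorithm cannot promise this, since one missing edge can force it to switch between the two perfect matchings of a long even cycle.
The question is how much stability a small loss in size can buy.

Varma and Yoshida~\cite{VY} formalized this question for the deletion of a random edge, and Yoshida and Zhou~\cite{YZhou} for the deletion of an arbitrary edge.
The (edge) \emph{sensitivity} of a deterministic algorithm $A$ on $G$ is
\[
  \max_{e\in E(G)}|A(G)\triangle A(G-e)|.
\]
\emph{Vertex sensitivity} is the same quantity for the deletion of a vertex.
For a randomized algorithm, one takes the earth mover's distance between the two output distributions.
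If the edges have weights $w$, the \emph{normalized weighted sensitivity} is $\max_e w(A(G)\triangle A(G-e))/w(e)$.

\paragraph{Deterministic sensitivity.}
A randomized bound is an expectation under a coupling, and the coupling may depend on the two graphs.
A deterministic bound is much stronger.
It fixes one matching for each of the $2^{\binom n2}$ graphs on $n$ vertices, and it holds for all neighboring pairs at once.

Yoshida and Zhou gave a deterministic $1/2$-approximation with sensitivity $\Delta^{O(6^\Delta+\log^*n)}$ for maximum degree $\Delta$.
They also proved that every deterministic constant-factor approximation, whatever its running time, has sensitivity $\Omega(\log^* n)$.
To our knowledge, no $o(n)$ upper bound was known on general graphs for any constant ratio.
Their paper ends by pointing to this gap, and by asking whether a $(1-\epsilon)$-approximation can have low normalized weighted sensitivity.

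\subsection{Our Contributions}
Our main result is that deterministic sensitivity is at most polylogarithmic, even for ratios close to one (Section~\ref{sec:det}).
Throughout, $\epsilon\in(0,1)$.

\begin{theorem}\label{thm:main}
There is a deterministic $(1-\epsilon)$-approximation algorithm for maximum matching whose edge sensitivity on every $n$-vertex graph is $O(\epsilon^{-20}\log^{15}n)$.
\end{theorem}

The dependence on $n$ cannot be removed, and the dependence on $1/\epsilon$ must be at least linear~\cite{YZhou}.
We have not optimized the exponents.
For comparison, the best previous \emph{randomized} $(1-\epsilon)$-approximation on general graphs has sensitivity $\sqrt n\,(\epsilon^{-1}\log n)^{O(1/\epsilon)}$~\cite{YZhang}.

The result extends to weights, with no assumption on their range (Section~\ref{sec:weighted}).

\begin{theorem}\label{thm:weighted}
For graphs with arbitrary positive edge weights, there is a deterministic $(1-\epsilon)$-approximation algorithm for maximum weighted matching with normalized weighted sensitivity $\poly(\epsilon^{-1}\log n)$.
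\end{theorem}

The weighted algorithm of~\cite{YZhou} has constant normalized weighted sensitivity, but it is randomized and its ratio is below $1/8$.

Both theorems come from a statement that is not specific to graphs (Section~\ref{sec:select}).
Let $\dH$ denote Hamming distance.
A real function is \emph{$c$-Lipschitz} if changing one coordinate of its argument changes its value by at most $c$.

\begin{theorem}[Stable seed selection]\label{thm:select}
Let $\Omega$ be a finite probability space, let $m,N\ge1$, and let $\theta\in(0,1]$.
For each $z\in\{0,1\}^m$, let $F_z:\Omega^N\to\mathbb R$ be $1$-Lipschitz.
Then there is a map $s:\{0,1\}^m\to\Omega^N$ such that, for all $z$ and $z'$,
\[
  F_z(s(z))\ge \E F_z-\theta N
  \qquad\text{and}\qquad
  \dH(s(z),s(z'))\le 800\,\theta^{-2}\ln^2(4mN)\cdot \dH(z,z').
\]
\end{theorem}

No relation between the functions $F_z$ is assumed.
To see how the theorem is used, suppose that the output set of an algorithm $A(z,s)$ changes by at most $D$ elements whenever one input bit or one seed coordinate changes.
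Then $z\mapsto A(z,s(z))$ is deterministic and has sensitivity $O(D\theta^{-2}\log^2(mN))$.
On every input, its size is at most $\theta DN$ below the expected size.
The last ingredient is a matching algorithm of this kind (Section~\ref{sec:rand}).

\begin{theorem}\label{thm:rand}
There is a polynomial-time randomized algorithm whose output is a $(1-\epsilon)$-approximate maximum matching in expectation, and which has edge and vertex sensitivity $O(\epsilon^{-6}\log^4 n)$ for every fixed value of its random bits.
\end{theorem}

Like the lower bound of~\cite{YZhou}, Theorems~\ref{thm:main} and~\ref{thm:weighted} concern sensitivity alone.
The map in Theorem~\ref{thm:select} can be found by exhaustive search, but we do not know how to evaluate it in polynomial time.

\subsection{Proof Sketch}
We begin with Theorem~\ref{thm:rand}.
When a graph is modified at one vertex, its maximum weighted matching changes along one alternating path or cycle.
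The path may be long, but it has only two ends.
So we use the optimum only through information that changes at the ends.

We offer a vertex $v$ a price for staying unmatched, allow it to use only neighbors whose names have a prescribed $i$-th bit, and record whether it accepts.
The answers to all such \emph{probes} spell out the name of the partner of $v$.
We probe many vertices in the same instance, so that polylogarithmically many instances suffice.
A modification changes at most two answers per instance, whatever the random bits are.
Simultaneous probes may disturb each other.
To make this rare, we place permanent random probes on a much larger set of vertices.
By symmetry, an alternating path is far more likely to end at one of these.

For Theorem~\ref{thm:select}, a fixed seed does not work.
It fails on a given input with probability $e^{-\Omega(\theta^2N)}$, whereas there are $2^m$ inputs, and for matchings $m\approx n^2$ and $N\le n$.
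We instead let each seed coordinate be a random function of a sparse random set of input bits.
This seed changes slowly with the input.
There may still be a huge number of bad inputs, but we show that they \emph{shatter}: they form well-separated clusters in the cube, each small enough for a union bound.
Each cluster therefore has one seed that is good on its whole neighborhood.
As the input approaches a cluster, we switch to that seed a few coordinates at a time.

For Theorem~\ref{thm:weighted}, we split the weights into geometric classes.
A first round thins every third class to a single matching.
This separates the problem into pieces of bounded weight ratio, which a second round solves.
With only two rounds, a change cannot cascade through the classes.

\subsection{Related Work}
Randomized greedy matching is a $1/2$-approximation with constant edge sensitivity~\cite{CHK,VY}.
Yoshida and Zhou~\cite{YZhou} also stated a randomized $(1-\epsilon)$-approximation with sensitivity $O_\epsilon(1)$.
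Yoshida and Zhang~\cite{YZhang} found a flaw in its analysis of vertex deletions, and we do not use that result.
Using Gibbs distributions, they proved a randomized bound of $\Delta^{O(1/\epsilon)}$ and the general bound quoted above.
For continuous changes of weights, Kumabe and Yoshida~\cite{KY} gave a randomized Lipschitz $(1/8-\epsilon)$-approximation.

The closest deterministic result is that of Berger, Kuszmaul, Polak, Tidor and Wein~\cite{BKPTW}.
They obtain polylogarithmic switching cost when any worker can take any task, that is, in a complete bipartite graph.
They too begin with a randomized construction that is always stable and may fail only in quality.
Their inputs are few enough for a union bound, and Theorem~\ref{thm:select} removes the need for this.
We use their theorem to hand out seeds to vertices.

Several other ingredients have known sources.
The alternating-path argument of Lemma~\ref{lem:exchange} is standard.
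Behnezhad~\cite{Beh} recently used it to bound covariances in stochastic matching.
Isolating an optimum by random weights goes back to~\cite{MVV}, and we use the memoryless variant of~\cite{MPX}.
The permanent probes are in the spirit of the pinning lemma~\cite{Mon}.
Our provisional seed has the form of a Nisan--Wigderson generator~\cite{NW}, applied to the input.
Shattering is due to Beck~\cite{Beck}; here it takes place in the space of all inputs.
Section~\ref{sec:weighted} adapts the weight classes of Gupta and Peng~\cite{GP} and the overlapping classes and substitution argument of Bernstein et al.~\cite{BCDLST}.

\subsection{Preliminaries}
Vertices belong to $[n]=\{1,\dots,n\}$, where $n\ge2$ is fixed and known to the algorithm.
We identify each vertex $u$ with a distinct binary string of length $\lceil\log_2 n\rceil$, and write $u[i]$ for its $i$-th bit.
For a weighted graph or edge set $H$, let $\mu(H)$ be the maximum weight of a matching in $H$.
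Let $V(M)$ be the set of vertices covered by $M$.

Auxiliary graphs may have \emph{loops}.
A loop is an edge $\{v\}$ that covers only $v$, and it can be simulated by an edge from $v$ to a new leaf.
Number all possible edges and loops once and for all.
Let $M^*(H)$ be the unique maximum weighted matching of $H$ that maximizes $\sum_{e\in M}2^{\mathrm{number}(e)}$.
For integer weights it is computable in polynomial time~\cite{Edm}.
Two graphs \emph{differ only at $v$} if they have the same edges not containing $v$, with the same weights.

\begin{lemma}\label{lem:exchange}
If $H$ and $H'$ differ only at $v$, then $M^*(H)\triangle M^*(H')$ contains at most two loops, and $|V(M^*(H))\triangle V(M^*(H'))|\le2$.
\end{lemma}
\begin{proof}
View loops as edges to leaves.
The symmetric difference consists of alternating paths and cycles.
A component avoiding $v$ is present in both graphs with the same weights.
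Switching it would improve one of the two matchings, either in weight or, at equal weight, in the tie-breaking sum.
So there is at most one component.
Its loops, and the vertices covered by just one of the matchings, lie at its ends.
\end{proof}

We use two concentration bounds.
A binomial variable $X$ with mean $\lambda$ satisfies $\Pr[X\le\lambda/2]\le e^{-\lambda/8}$ and $\Pr[X\ge2\lambda]\le e^{-\lambda/3}$.
A $1$-Lipschitz function $F$ of $N$ independent variables satisfies McDiarmid's inequality~\cite{McD},
\begin{equation}\label{eq:mcd}
  \Pr[F\le \E F-t]\le e^{-2t^2/N}\qquad(t\ge0).
\end{equation}

\section{Randomized \texorpdfstring{$(1-\epsilon)$}{(1-epsilon)}-Approximation, Stable for Every Seed}\label{sec:rand}
This section proves Theorem~\ref{thm:rand}.
For later use we allow integer weights $w(e)\in[W]$, and we also bound the effect of changing the seed.

\subsection{Algorithm Description}
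The procedure takes a graph $G$, a set $U\subseteq[n]$, and a seed for each vertex of $U$.
Its parameters are
\begin{gather*}
  \gamma=\frac1{\lceil 40W/\epsilon\rceil},\qquad
  K=\Bigl\lceil\frac1\gamma\ln\frac n\gamma\Bigr\rceil,\qquad
  \Lambda=\frac K\gamma,\\
  P=2\Lambda W,\qquad
  Q=2P\lceil\log_2 n\rceil,\qquad
  T=\frac{Q^2}{\gamma^2}.
\end{gather*}
Thus $T=\poly(W\epsilon^{-1}\log n)$.
If $W=1$ and $\epsilon\ge1/n$, then $T=O(\epsilon^{-6}\log^4n)$.

A \emph{probe} is a triple $(i,b,p)$ of a bit position $i$, a bit $b$, and a price $p\in[P]$.
We number the probes $0,\dots,Q-1$.
To \emph{apply} $(i,b,p)$ at $v$, delete all edges $uv$ with $u[i]\ne b$, and add a loop of weight $p$ at $v$.
Probes at distinct vertices commute.
In a graph $H'$ obtained by applying probes, a probed vertex \emph{accepts} if its loop is in $M^*(H')$, and \emph{refuses} otherwise.
This is its \emph{answer}.

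The seed of a vertex $v$ has the following independent parts.
\begin{itemize}
\item For each $u\in[n]$, a number $Y_{v,u}=\min\{K,Y\}$, where $Y$ is geometric: $\Pr[Y\ge j]=(1-\gamma)^j$ for $j=0,1,\dots$.
\item A bit that makes $v$ an \emph{anchor} with probability $\gamma$.
\item A uniformly random probe $q_v$ and a uniformly random shift $\sigma_v\in\{0,\dots,T-1\}$.
\end{itemize}
So each seed is an element of the same finite probability space $\Omega$.
Algorithm~\ref{alg:probe} gives the procedure.
Every non-anchor receives every probe exactly once.
The output is a matching, because every vertex names at most one partner.

\begin{algorithm}[t]
\caption{$\PM(G,U,(s_v)_{v\in U})$}\label{alg:probe}
Let $\tilde G$ be $G[U]$ with weights $\tilde w(uv)=\Lambda w(uv)+Y_{v,u}$ for $v<u$\;
Let $H$ be $\tilde G$ with $q_v$ applied at every anchor $v$\;
\For{$t=0$ \KwTo $T-1$}{
  Let $H_t$ be $H$ with probe number $(t+\sigma_v)\bmod T$ applied at every non-anchor $v$ for which this number is less than $Q$\;
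  Record the answers of these vertices in $H_t$\;
}
\For{each non-anchor $v\in U$ and each bit position $i$}{
  For $b\in\{0,1\}$, let $r_v(i,b)$ be the number of prices $p$ for which $v$ refused $(i,b,p)$\;
  Set the $i$-th bit of $\pi(v)$ to $1$ if $r_v(i,1)>r_v(i,0)$, and to $0$ otherwise\;
}
\Return the edges $uv$ of $G[U]$ between non-anchors with $\pi(u)=v$ and $\pi(v)=u$\;
\end{algorithm}

\subsection{Approximation Ratio}
Let the seeds be independent, let $k=|U|$, and let $B\subseteq U$ be the set of anchors.
We show that the output contains most of $M^*(H)$.
Note that all weights in $H$ are integers in $[P]$.

For a non-anchor $v$ and a neighbor $u$ of $v$ in $H$, define
\[
  g_v(u)=\tilde w(uv)+\mu(H-u-v)-\mu(H-v).
\]
Let $h_v(u)$ be the maximum of $0$ and the values $g_v(u')$ over the other neighbors $u'$ of $v$.
Call $v$ \emph{ambiguous} if $g_v(u)-h_v(u)\in\{0,1\}$ for some $u$.
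The \emph{solo answer} of $v$ to a probe is its answer when only this probe is added to $H$.
Call $v$ \emph{disturbed} if one of its recorded answers differs from the corresponding solo answer.

\begin{lemma}\label{lem:decode}
Let $v$ be a non-anchor that is neither ambiguous nor disturbed.
If $uv\in M^*(H)$, then $\pi(v)=u$.
\end{lemma}
\begin{proof}
Write $h=h_v(u)$.
Optimality of $M^*(H)$ gives $g_v(u)\ge h$, and hence $h+2\le g_v(u)\le P$.
Apply $(i,b,p)$ at $v$ in $H$.
The best matching using the new loop has weight $\mu(H-v)+p$.
The best matching avoiding it has weight
\[
  \mu(H-v)+\max\bigl(\{0\}\cup\{g_v(u'):u'[i]=b\}\bigr).
\]
If $b=u[i]$, then $v$ refuses all prices $p\le h+1$.
If $b\ne u[i]$, then $v$ accepts all prices $p\ge h+1$.
Thus $r_v(i,u[i])\ge h+1>r_v(i,1-u[i])$ for every $i$.
\end{proof}

\begin{lemma}\label{lem:ambiguous}
The expected number of ambiguous vertices is at most $4\gamma k$.
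\end{lemma}
\begin{proof}
Condition on the anchors and their probes.
Fix a non-anchor $v$, and condition on the weights of the edges not containing $v$.
Each $g_v(u)$ is now a fixed integer plus the perturbation of $uv$, and these perturbations are independent.
Replace them by their untruncated versions.
This changes them with probability at most $n(1-\gamma)^K\le\gamma$.

A geometric variable satisfies $\Pr[Y\ge c+2]\ge(1-\gamma)^2\Pr[Y\ge c]$ for every integer $c$.
Since $h_v(u)$ is independent of $g_v(u)$ and $(1-\gamma)^{-2}-1\le3\gamma$, we get
\[
  \Pr\bigl[g_v(u)-h_v(u)\in\{0,1\}\bigr]\le3\gamma\Pr\bigl[g_v(u)\ge h_v(u)+2\bigr].
\]
The events on the right are disjoint for different $u$.
So $v$ is ambiguous with probability at most $\gamma+3\gamma$.
\end{proof}

The next lemma is the reason for having anchors.

\begin{lemma}\label{lem:disturbed}
The expected number of disturbed vertices is at most $2\gamma k$.
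\end{lemma}
\begin{proof}
Fix $\tilde G$ and $t$, and let $J$ be the set of non-anchors probed in $H_t$.
Given $B$ and $J$, the probes at the vertices of $B\cup J$ are independent and uniform.
We may therefore first draw and fix a uniform probe for every vertex of $U$, and then draw $B$ and $J$ independently of these probes.

For $v\in S\subseteq U$, let $a_v(S)$ be the answer of $v$ when the probes of the vertices in $S$ are applied to $\tilde G$.
We must count the vertices $v\in J$ with $a_v(B\cup J)\ne a_v(B\cup\{v\})$.
By Lemma~\ref{lem:exchange}, for every $u\notin S$,
\begin{equation}\label{eq:two}
  |\{v\in S:a_v(S)\ne a_v(S\cup\{u\})\}|\le2.
\end{equation}

Condition on $|B|=b$ and $|J|=j\ge1$.
Take a uniformly random ordering $v_1,\dots,v_k$ of $U$, and let $S_i=\{v_1,\dots,v_i\}$.
We may set $B=S_b$ and $J=S_{b+j}\setminus S_b$.
Then $v=v_{b+1}$ is a uniform element of $J$.
For $i\ge b+1$, the vertex $v$ is also uniform in $S_i$, given the set $S_i$ and the vertex $v_{i+1}$.
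Hence~\eqref{eq:two} gives
\[
  \Pr[a_v(S_{b+1})\ne a_v(S_{b+j})]
  \le\sum_{i=b+1}^{b+j-1}\Pr[a_v(S_i)\ne a_v(S_{i+1})]
  \le\frac{2(j-1)}{b+1}.
\]

Given $B$, the size of $J$ is binomial with at most $k$ trials and success probability $Q/T$.
Also $|B|$ is binomial, so $\E[1/(|B|+1)]\le1/(\gamma(k+1))$.
The expected number of recorded answers in $H_t$ that differ from the solo answers is therefore at most
\[
  2\,\E\left[\frac{|J|(|J|-1)}{|B|+1}\right]\le\frac{2(kQ/T)^2}{\gamma(k+1)}\le\frac{2\gamma k}{T}.
\]
Summing over $t$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:approx}
If $U=V(M^*(G))$, then the output of Algorithm~\ref{alg:probe} has expected weight at least $(1-\epsilon/2)\mu(G)$.
\end{lemma}
\begin{proof}
The edges of $M^*(G)$ that avoid $B$ are present in $H$, so $\mu(H)\ge\Lambda(\mu(G)-W|B|)$.
Let $M$ be the set of edges of $M^*(H)$ that avoid $B$.
It has no loops, and $\tilde w(M)\ge\mu(H)-P|B|$.
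Hence
\[
  w(M)\ge\frac{\tilde w(M)-Kk}{\Lambda}\ge\mu(G)-3W|B|-\gamma k.
\]
By Lemma~\ref{lem:decode}, an edge of $M$ is output unless one of its endpoints is ambiguous or disturbed.
We have $\E|B|=\gamma k$.
So Lemmas~\ref{lem:ambiguous} and~\ref{lem:disturbed} give expected weight at least $\mu(G)-10\gamma Wk$.
Finally, $10\gamma W\le\epsilon/4$ and $k\le2\mu(G)$.
\end{proof}

\subsection{Sensitivity of Algorithm~\ref{alg:probe}}
A \emph{local change at $v$} may alter the edges containing $v$ and their weights, the membership of $v$ in $U$, and the seed of $v$.
Put $D=4T+2$.

\begin{lemma}\label{lem:local}
For all values of the seeds, a local change alters the output of Algorithm~\ref{alg:probe} by at most $D$ edges.
\end{lemma}
\begin{proof}
The old and new versions of each $H_t$ differ only at $v$, and every other vertex receives the same probes as before.
By Lemma~\ref{lem:exchange}, at most two of the other vertices change their answer in $H_t$.
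So $\pi(u)$ changes for at most $2T$ vertices $u\ne v$.
Every edge in the symmetric difference of the two outputs contains $v$ or one of these vertices.
Each vertex lies in at most one edge of each output.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rand}]
If $\epsilon<1/n$, output $M^*(G)$, which has sensitivity at most $n<1/\epsilon$.
Otherwise, draw a seed for every vertex of $[n]$, and run Algorithm~\ref{alg:probe} with $W=1$ and $U=V(M^*(G))$.
This takes polynomial time, and Lemma~\ref{lem:approx} gives the ratio.
Deleting an edge or a vertex changes $G$ only at one vertex.
By Lemma~\ref{lem:exchange}, it changes $U$ by at most two vertices.
These are at most three local changes, so the sensitivity is at most $3D$.
\end{proof}

\section{Stable Seed Selection}\label{sec:select}
This section proves Theorem~\ref{thm:select}, and its notation is independent of the rest of the paper.
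Set
\[
  \ell=\ln(4mN),\qquad \alpha=\frac{\theta^2N}{200},\qquad \rho=\frac{\ell^2}{\alpha},\qquad r=\Bigl\lceil\frac\ell\rho\Bigr\rceil.
\]
If $\rho>1$, then $N<200\,\theta^{-2}\ell^2$, and we may let $s(z)$ be any maximizer of $F_z$.
So assume $\rho\le1$.
Then $\alpha\ge\ell^2>\ell>1$ and $r\le2\ell/\rho$.
A Hamming ball of radius $2r$ in $\{0,1\}^m$ therefore has size at most
\begin{equation}\label{eq:ball}
  (m+1)^{2r}\le e^{4\alpha}.
\end{equation}

\subsection{Hashing the Input}
The $i$-th seed coordinate will be computed from the input bits in a set $S_i$.

\begin{lemma}\label{lem:sets}
There are sets $S_1,\dots,S_N\subseteq[m]$ with the following properties.
\begin{enumerate}
\item[(a)] Every element of $[m]$ lies in at most $2\rho N$ of the sets.
\item[(b)] For all $I\subseteq[N]$ with $|I|\ge\theta N/4$ and all $Y\subseteq[m]$ with $|Y|\ge16\ell/\rho$, some $i\in I$ satisfies $|S_i\cap Y|\ge\rho|Y|/2$.
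\end{enumerate}
\end{lemma}
\begin{proof}
Put each element in each set independently with probability $\rho$.
Since $\rho N=200\,\theta^{-2}\ell^2$, property (a) fails with probability at most $me^{-\rho N/3}\le1/4$.

For (b), it suffices to consider $|I|=a:=\lceil\theta N/4\rceil$.
Note that $\rho a\ge16\ell$.
If $|Y|=y\ge16\ell/\rho$, then
\[
  \Pr\Bigl[\sum_{i\in I}|S_i\cap Y|\le\rho ay/2\Bigr]\le e^{-\rho ay/8}\le e^{-\ell a}e^{-\ell y}\le N^{-a}(4m)^{-y}.
\]
A union bound over $I$ and $Y$ shows that (b) fails with probability at most $\sum_{y\ge1}4^{-y}=1/3$.
\end{proof}

Fix such sets.
Given $Z\subseteq\{0,1\}^m$, call an index $i$ \emph{stale} for $z$ if $z$ agrees on $S_i$ with some member of $Z$.
The \emph{closure} $\Cl(Z)$ is the set of inputs with at least $\theta N/4$ stale indices.
It contains $Z$.
We next show that its members have short descriptions.

\begin{lemma}\label{lem:closure}
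If $|Z|\le m$, then $|\Cl(Z)|\le e^{19\alpha}$.
\end{lemma}
\begin{proof}
Let $z\in\Cl(Z)$.
We cover $[m]$ greedily by sets $S_i$ with $i$ stale for $z$.
While at least $16\ell/\rho$ elements are uncovered, Lemma~\ref{lem:sets}(b) provides such a set containing at least a $\rho/2$ fraction of them.
Let $g=\lceil2\ell/\rho\rceil\le3\ell/\rho$.
Since $m(1-\rho/2)^g<1$, there is a list of $g$ stale indices, possibly with repetitions, whose sets miss fewer than $16\ell/\rho$ elements.

The input $z$ is determined by this list, by an agreeing member of $Z$ for each index, and by its bits at the missed elements.
Hence $|\Cl(Z)|\le(Nm)^g\,2^{16\ell/\rho}\le e^{3\alpha+16\alpha}$.
\end{proof}

Choose functions $f_i:\{0,1\}^{S_i}\to\Omega$, drawing all their values independently from $\Omega$.
The \emph{provisional seed} of $z$ is
\[
  \hat s(z)=\bigl(f_1(z|_{S_1}),\dots,f_N(z|_{S_N})\bigr).
\]
By Lemma~\ref{lem:sets}(a), flipping one bit of $z$ changes at most $2\rho N$ coordinates of $\hat s(z)$.

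We will later overwrite a prefix of this seed, so we ask that it stay good when any prefix is redrawn.
For $0\le k\le N$ and $x\in\Omega^N$, let
\[
  F_z^k(x)=\E_{\sigma\sim\Omega^N}F_z(\sigma_1,\dots,\sigma_k,x_{k+1},\dots,x_N).
\]
Each $F_z^k$ is $1$-Lipschitz and has mean $\E F_z$.
Call $z$ \emph{bad} if $F_z^k(\hat s(z))<\E F_z-\theta N/2$ for some $k$.

\subsection{Shattering of the Bad Inputs}
Join two bad inputs if their distance is at most $2r$.
The connected components of this graph are called \emph{clusters}.

\begin{lemma}\label{lem:shatter}
For some choice of $f_1,\dots,f_N$, every cluster has at most $e^{19\alpha}$ elements.
\end{lemma}
\begin{proof}
Call a sequence $z_1,\dots,z_t$ a \emph{chain} if, for each $j\ge2$, the input $z_j$ lies outside $\Cl(\{z_1,\dots,z_{j-1}\})$ but within distance $2r$ of this closure.
This notion does not depend on the functions $f_i$.
By Lemma~\ref{lem:closure} and~\eqref{eq:ball}, there are at most $2^me^{23\alpha m}$ chains of length $m$.

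Fix such a chain and an index $j$.
Condition on $\hat s(z_1),\dots,\hat s(z_{j-1})$, which determine whether $z_1,\dots,z_{j-1}$ are bad.
This fixes fewer than $\theta N/4$ coordinates of $\hat s(z_j)$, namely the stale ones.
The other coordinates remain independent samples from $\Omega$.
Redrawing the stale coordinates yields a sample $x$ from $\Omega^N$ with $\dH(x,\hat s(z_j))<\theta N/4$.
If $z_j$ is bad, then $F_{z_j}^k(x)\le\E F_{z_j}-\theta N/4$ for some $k$.
By~\eqref{eq:mcd}, the conditional probability that $z_j$ is bad is at most
\[
  (N+1)e^{-\theta^2N/8}=(N+1)e^{-25\alpha}\le e^{-24\alpha}.
\]
So the expected number of chains of $m$ bad inputs is at most $2^me^{-\alpha m}<1$.
Fix functions $f_i$ for which there is no such chain.

Let $C$ be a cluster, and let $Z$ be the set of elements of a longest chain inside $C$.
Then $1\le|Z|<m$.
Suppose that $C\not\subseteq\Cl(Z)$.
Since $C$ is connected and meets $\Cl(Z)$, some element of $C\setminus\Cl(Z)$ is within distance $2r$ of $\Cl(Z)$.
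This element extends the chain, a contradiction.
Thus $C\subseteq\Cl(Z)$, and Lemma~\ref{lem:closure} applies.
\end{proof}

\subsection{Repairing the Seed}
\begin{proof}[Proof of Theorem~\ref{thm:select}]
Fix the functions given by Lemma~\ref{lem:shatter}.
If no input is bad, take $s=\hat s$.
Otherwise, let $d(z)$ be the distance from $z$ to the nearest bad input, and put
\[
  k(z)=\max\bigl\{0,\lceil N(1-d(z)/r)\rceil\bigr\}.
\]
If $k(z)>0$, then $d(z)<r$, and the bad inputs within distance $r$ of $z$ all belong to one cluster $C(z)$.
For every $z$ we have
\begin{equation}\label{eq:prefix}
  F_z^{k(z)}(\hat s(z))\ge\E F_z-\theta N/2.
\end{equation}
If $z$ is not bad, this holds by definition.
If $z$ is bad, then $k(z)=N$ and the left side equals $\E F_z$.

We choose one seed $\sigma^C\in\Omega^N$ for each cluster $C$.
We then obtain $s(z)$ from $\hat s(z)$ by replacing its first $k(z)$ coordinates with those of $\sigma^{C(z)}$.
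When $k(z)=0$, this means $s(z)=\hat s(z)$, and~\eqref{eq:prefix} is already the required bound on $F_z(s(z))$.

Draw $\sigma^C$ at random.
For an input $z$ with $k(z)>0$ and $C(z)=C$, the value $F_z(s(z))$ is a $1$-Lipschitz function of $\sigma^C$.
Its mean is the left side of~\eqref{eq:prefix}.
By~\eqref{eq:mcd},
\[
  \Pr[F_z(s(z))<\E F_z-\theta N]\le e^{-\theta^2N/2}=e^{-100\alpha}.
\]
There are at most $e^{23\alpha}$ such inputs, by Lemma~\ref{lem:shatter} and~\eqref{eq:ball}.
So some $\sigma^C$ works for all of them.
This proves the first assertion.

For the second, it suffices to consider $z$ and $z'$ at distance one.
Then $|k(z)-k(z')|\le N/r+1$.
If both numbers are positive, a bad input nearest to $z'$ is within distance $r$ of $z$, and so $C(z)=C(z')$.
Thus in all cases $s(z)$ and $s(z')$ agree on the first $\min\{k(z),k(z')\}$ coordinates.
Beyond coordinate $\max\{k(z),k(z')\}$, both equal their provisional seeds.
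Therefore
\[
  \dH(s(z),s(z'))\le N/r+1+2\rho N\le4\rho N=800\,\theta^{-2}\ell^2.\qedhere
\]
\end{proof}

\section{Deterministic \texorpdfstring{$(1-\epsilon)$}{(1-epsilon)}-Approximation for General Graphs}\label{sec:det}
We prove Theorem~\ref{thm:main} in a stronger form, which allows small weights and a set of forbidden vertices.

\begin{theorem}\label{thm:bounded}
There is a deterministic algorithm that takes a graph $G$ on $[n]$ with weights in $[W]$ and a set $X\subseteq[n]$, and outputs a matching of $G-X$ of weight at least $(1-\epsilon)\mu(G-X)$.
Inserting or deleting one edge of $G$, or one element of $X$, changes the output by at most
\[
  L=O\bigl(\epsilon^{-2}W^2D^3\log^3(nW)\bigr)=\poly(W\epsilon^{-1}\log n)
\]
edges, where $D$ is as in Lemma~\ref{lem:local}.
\end{theorem}

For $W=1$, $X=\emptyset$ and $\epsilon\ge1/n$, we have $D=O(\epsilon^{-6}\log^4n)$, and Theorem~\ref{thm:main} follows.
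For $\epsilon<1/n$ we again output $M^*(G)$.

\subsection{Algorithm Description}
The error in Theorem~\ref{thm:select} is proportional to the number of seed coordinates, while $\mu(G)$ may be much smaller than $n$.
We therefore let the vertices of $U$ take their seeds from the first $O(|U|)$ coordinates.
This uses the following result.

\begin{theorem}[Theorem~1 in~\cite{BKPTW}]\label{thm:workers}
For all $a,t\ge2$, one can choose for every multiset of $a$ tasks from $[t]$ a one-to-one assignment of $a$ workers to these tasks, so that replacing one task changes the assignment of $O(\log a\log(at))$ workers.
\end{theorem}

For $g=0,\dots,\lfloor\log_2n\rfloor$, let \emph{group $g$} consist of $2^g$ \emph{slots}.

\begin{lemma}\label{lem:slots}
For every $U\subseteq[n]$ there is an injection $\phi_U$ from $U$ to the slots, using only groups with $2^g\le|U|$, such that adding a vertex to $U$ changes the slots of $O(\log^3n)$ vertices.
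\end{lemma}
\begin{proof}
Sort $U$, and send the vertices with ranks in $[2^g,2^{g+1})$ to group $g$.
Pad them to $2^g$ tasks with copies of a dummy task $n+1$.
Assign the slots of the group to these tasks by Theorem~\ref{thm:workers}, or trivially if $g=0$.
Adding a vertex to $U$ replaces at most one task in each group.
\end{proof}

Encode $(G,X)$ by a string $z$ of $m=W\binom n2+n$ bits.
There is one bit for each pair of a possible edge and a weight, and one bit for each possible element of $X$.
To give every string a meaning, let an edge have the largest weight whose bit is set, and be absent if none is set.
Write $G_z$ for the resulting graph $G-X$, and let $U_z=V(M^*(G_z))$.

Suppose that every slot holds a seed from $\Omega$, and let $x^g\in\Omega^{2^g}$ list the seeds in group $g$.
Run $\PM$ on $G_z$ and $U_z$, giving each $v\in U_z$ the seed in slot $\phi_{U_z}(v)$.
Let $M_z(x^0,x^1,\dots)$ be the output and $\Phi_z(x^0,x^1,\dots)$ its weight.
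Each slot serves at most one vertex, so $\Phi_z$ is $WD$-Lipschitz by Lemma~\ref{lem:local}.

Put $\theta=\epsilon/(8WD)$.
We define maps $s^g:\{0,1\}^m\to\Omega^{2^g}$ in increasing order of $g$.
The map $s^g$ is given by Theorem~\ref{thm:select}, applied with $N=2^g$ to the $1$-Lipschitz functions
\[
  F_z(x)=\frac1{WD}\E_{x^{g+1},x^{g+2},\dots}\Phi_z\bigl(s^0(z),\dots,s^{g-1}(z),x,x^{g+1},x^{g+2},\dots\bigr).
\]
On input $z$, the algorithm outputs $M_z(s^0(z),s^1(z),\dots)$.

The injections $\phi_U$ and the maps $s^g$ form finite tables that depend only on $n$, $W$ and $\epsilon$.
The algorithm can find the lexicographically first valid tables by exhaustive search.

\subsection{Approximation Ratio and Sensitivity}
\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Distinct vertices use distinct slots, so Lemma~\ref{lem:approx} gives $\E\Phi_z\ge(1-\epsilon/2)\mu(G_z)$.
Now fix the groups one at a time.
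Setting group $g$ to $s^g(z)$ lowers the conditional expectation of $\Phi_z$ by at most $WD\theta2^g=\epsilon2^g/8$.
If $2^g>|U_z|$, the group is unused and there is no loss.
The total loss is thus at most $\epsilon|U_z|/4\le\epsilon\mu(G_z)/2$, which proves the ratio.

An update flips one bit of $z$, giving a string $z'$.
The graphs $G_z$ and $G_{z'}$ differ only at one vertex, so $|U_z\triangle U_{z'}|\le2$ by Lemma~\ref{lem:exchange}.
By Lemma~\ref{lem:slots}, $O(\log^3n)$ vertices change slots.
By Theorem~\ref{thm:select}, the seeds change in $O(\theta^{-2}\log^2(nW))$ slots of each group.
So the two calls to $\PM$ are related by $O(\theta^{-2}\log^3(nW))$ local changes.
By Lemma~\ref{lem:local}, each of them alters at most $D$ edges.
\end{proof}

\subsection{Applications to Online Matching with Replacements}
Suppose that edges are inserted and deleted over time, and that we always output the matching of Theorem~\ref{thm:main}.
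Then every output is $(1-\epsilon)$-approximate, and every update causes $\poly(\epsilon^{-1}\log n)$ replacements.
This holds for sequences of any length, chosen with full knowledge of the algorithm.
By Theorem~\ref{thm:bounded}, updates may also switch vertices off and on, provided that their edges remain part of the input.

Small worst-case recourse was known for algorithms that remember their previous output~\cite{SS}.
Here the output is a function of the current input alone.
It reveals nothing else about the past, and parties who share neither state nor randomness agree on it.

\section{Weighted Sensitivity and Maximum Weighted Matching}\label{sec:weighted}
This section deduces Theorem~\ref{thm:weighted} from Theorem~\ref{thm:bounded}.

\subsection{Algorithm Description}
Let $\beta=\lceil74/\epsilon\rceil$.
For $i\in\mathbb Z$, let $E_i$ be the set of edges with weight in $[\beta^i,\beta^{i+1})$.
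For an edge set $F$ with weights in $[\beta^i,\beta^{i+3})$, let $A_i(F,X)$ be the output of Theorem~\ref{thm:bounded}, run with accuracy $1/\beta$, with $W=\beta^4$, and with weights $\lfloor w(e)/\beta^{i-1}\rfloor$.
Rounding loses at most a $1/\beta$ fraction of each weight, so
\begin{equation}\label{eq:box}
  w(A_i(F,X))\ge(1-2/\beta)\,\mu(F-X).
\end{equation}
One update to $F$ or $X$ changes $A_i(F,X)$ by at most $L=\poly(\epsilon^{-1}\log n)$ edges.
Algorithm~\ref{alg:weighted} calls these procedures in two rounds.
Only finitely many calls have a nonempty edge set.

\begin{algorithm}[t]
\caption{Deterministic algorithm for maximum weighted matching}\label{alg:weighted}
\For{$i\in3\mathbb Z$}{
  $R_i\gets E_{i-1}\cup E_i\cup E_{i+1}$\;
  $M_i\gets A_{i-1}(R_i,\emptyset)$ and $F_i\gets M_i\cap E_i$\;
}
\For{$i\in3\mathbb Z$}{
  $B_i\gets F_i\cup E_{i+1}\cup E_{i+2}$\;
  $N_i\gets A_i(B_i,V(F_{i+3}))$\;
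}
\Return the edges of each $N_i$ that share no endpoint with any $N_j$, $j>i$\;
\end{algorithm}

\subsection{Approximation Ratio}
Write $\mu=\mu(G)$.
Call a sequence of matchings \emph{separated} if, whenever edges from two of them share an endpoint, the edge from the later matching is at least $\beta$ times as heavy.
In a separated sequence, the weights at each vertex grow geometrically.
So the earlier edges that touch an edge $e$ have total weight at most
\begin{equation}\label{eq:geom}
  2w(e)(\beta^{-1}+\beta^{-2}+\cdots)\le4w(e)/\beta.
\end{equation}
Consequently, the edges that touch no later edge form a matching with at least a $1-4/\beta$ fraction of the total weight.

Optimal matchings of the even classes $E_i$ form a separated sequence, and so do those of the odd classes.
It follows that
\begin{equation}\label{eq:sum}
  \sum_{i\in3\mathbb Z}\mu(R_i)\le\sum_{i\in\mathbb Z}\mu(E_i)\le4\mu.
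\end{equation}
From now on, $i$ and $j$ range over $3\mathbb Z$.
The sequence $(N_i)$ is also separated.
Indeed, edges of $N_i$ have weight below $\beta^{i+3}$ and avoid $V(F_{i+3})$, while all later edges outside $F_{i+3}$ have weight at least $\beta^{i+4}$.

\begin{lemma}\label{lem:blocks}
$\sum_i\mu(B_i-V(F_{i+3}))\ge(1-68/\beta)\mu$.
\end{lemma}
\begin{proof}
Let $O$ be a maximum weighted matching.
Put $O_i=O\cap R_i$ and $X_i=\bigcup_{j>i}V(O_j)$.
Edges of $O_j$ have weight at least $\beta^{j-1}$, so
\begin{equation}\label{eq:X}
  \sum_i|X_i|\beta^{i+1}\le\sum_j4|O_j|\beta^{j-2}\le4\mu/\beta.
\end{equation}

\emph{Step 1: substituting $F_i$ into $O_i$.}
The graph $O_i\cup M_i$ has maximum degree at most two, and the vertices of $X_i$ have degree at most one in it.
For each $x\in X_i$, follow the path starting at $x$ and mark its first edge in $E_i$, if there is one.
Remove the marked edges, of which there are at most $|X_i|$.
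Call a remaining component \emph{active} if it contains an edge of $E_i$.
By construction, active components avoid $X_i$.

Let $O_i'$ consist of the $M_i$-edges in active components and the $O_i$-edges in the other components.
The opposite choice is also a matching in $R_i$.
By~\eqref{eq:box}, it has weight at most $w(M_i)+2\mu(R_i)/\beta$.
The two choices together weigh at least $w(O_i)+w(M_i)-2|X_i|\beta^{i+1}$.
Hence
\[
  w(O_i')\ge w(O_i)-2|X_i|\beta^{i+1}-2\mu(R_i)/\beta.
\]
The matching $O_i'$ avoids $X_i$, satisfies $O_i'\cap E_i\subseteq F_i$, and contains all unmarked edges of $F_i$.
So an edge of $O_i'\cap E_{i-1}$ that touches $V(F_i)$ must touch a marked edge.
Delete all such edges from $O_i'$, at a cost of at most $2|X_i|\beta^i\le|X_i|\beta^{i+1}$.
By~\eqref{eq:sum} and~\eqref{eq:X}, we now have $\sum_iw(O_i')\ge(1-20/\beta)\mu$.

\emph{Step 2: removing conflicts.}
Let $Y_j=(V(O_j')\setminus V(O_j))\cup V(F_j)$.
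A vertex of $V(O_j')\setminus V(O_j)$ is an end of an active path.
There are at most $|F_j|+|O\cap E_j|$ active components, and a matching in $E_j$ has at most $\mu(E_j)/\beta^j$ edges.
Thus $|Y_j|\le6\mu(E_j)/\beta^j$.

For all $i<j$, delete the edges of $O_i'$ that touch $Y_j$.
One vertex of $Y_j$ costs at most $\sum_{i\le j-3}\beta^{i+2}\le2\beta^{j-1}$.
By~\eqref{eq:sum}, the total cost is at most $48\mu/\beta$.
For $i<j$, what remains of $O_i'$ avoids both $V(O_j)$ and $Y_j$, and hence avoids $V(O_j')$.
So the remaining edges form a matching $O'$ of weight at least $(1-68/\beta)\mu$.

The edges of $O'$ in $E_i\cup E_{i+1}\cup E_{i+2}$ belong to $B_i$.
Those in $E_{i+2}$ avoid $V(F_{i+3})$ by Step~1 for the index $i+3$, and the others avoid it by Step~2.
Summing over $i$ proves the lemma.
\end{proof}

By Lemma~\ref{lem:blocks}, inequality~\eqref{eq:box}, and the separation of $(N_i)$, the output of Algorithm~\ref{alg:weighted} is a matching of weight at least
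\[
  (1-4/\beta)(1-2/\beta)(1-68/\beta)\mu\ge(1-\epsilon)\mu.
\]

\subsection{Sensitivity Analysis}
\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
It remains to bound the effect of deleting an edge $e$.
Let $e\in R_i$, so that $w(e)\ge\beta^{i-1}$.
In the first round only $M_i$ can change, and it changes by at most $L$ edges.
In the second round only two calls are affected.
The call for $N_i$ sees at most $L+1$ updates, and the call for $N_{i-3}$ sees at most $2L+1$.
So the sequence $(N_j)$ changes in at most $5L^2$ edges, each of weight less than $\beta^{i+3}\le\beta^4w(e)$.

Suppose that some other edge is output in exactly one of the two runs.
In the run where it is dropped, it touches a later edge $f$, and $f$ must be one of the changed edges.
By~\eqref{eq:geom}, the edges charged to $f$ in this way weigh at most $w(f)$ in total.
Hence the symmetric difference of the two outputs has weight at most $10\beta^4L^2w(e)$.
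\end{proof}

\section{Conclusion and Open Questions}
Near-optimal matchings can be chosen deterministically with polylogarithmic sensitivity, in all graphs and for all positive weights.
For any fixed approximation ratio below one, the optimal deterministic sensitivity now lies between $\Omega(\log^*n)$ and $\log^{O(1)}n$.
Its exact order remains open.

Can Theorem~\ref{thm:main} be achieved in polynomial time?
The obstacle is the repair step, which needs the distance to the nearest bad input and the seed of its cluster.
Another question is deterministic vertex sensitivity when the edges of the deleted vertex disappear from the input.
Such a deletion can flip $n-1$ input bits, so Theorem~\ref{thm:select} gives no useful bound, although Theorem~\ref{thm:rand} still applies.
Finally, it would be interesting to know which other problems have algorithms that are stable for every seed, and can therefore be derandomized in the same way.

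\end{document}
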